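\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\e{\varepsilon}
\def\om{\omega}
\def\n{\nabla}
\def\E{\mathcal E}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\spt}{spt}

\title{Sharp conditions for the partial regularity of optimal transport maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the moduli of continuity of the cost and of the densities for which optimal transport maps are homeomorphisms outside a closed set of measure zero. For H\"older densities, the exact requirement is Dini continuity of the mixed second derivatives of the cost. For costs that are only $C^2$, the optimal map between two uniform densities can have a dense set of discontinuities.
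\end{abstract}

\maketitle

\section{Introduction}

A basic question in optimal transport is how much of the regularity of the data is inherited by the optimal map. Full regularity needs strong assumptions. For the quadratic cost one needs a convex target (Caffarelli \cite{Caf}), and for other costs one needs in addition the condition of Ma, Trudinger and Wang \cite{MTW,Loe}.

Without these assumptions one can still hope for regularity outside a closed negligible set. For the quadratic cost this was proved by Figalli \cite{F} and Figalli--Kim \cite{FK}. To describe the general case, let $X,Y\subset\R^n$ be bounded open sets and consider the following conditions on $c:X\times Y\to\R$.
\begin{enumerate}
\item[{\bf (C0)}] $c$ is of class $C^1$, $c$ and $Dc$ are bounded, and $D_{xy}c$ exists and is continuous. The families $\{D_xc(\cdot,y)\}_{y\in Y}$ and $\{D_yc(x,\cdot)\}_{x\in X}$ are equicontinuous at every point.
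\item[{\bf (C1)}] $y\mapsto D_xc(x,y)$ is injective for each $x\in X$.
\item[{\bf (C2)}] $x\mapsto D_yc(x,y)$ is injective for each $y\in Y$.
\item[{\bf (C3)}] $D_{xy}c$ is invertible at every point.
\end{enumerate}
Condition {\bf (C0)} holds if $\|c\|_{C^2(X\times Y)}<\infty$, but it does not require $D_{xx}c$ or $D_{yy}c$ to exist. De Philippis and Figalli proved the following result, together with its analogue for the cost $d^2/2$ on smooth Riemannian manifolds.

\begin{theorem}[\cite{DF}]\label{thm:DF}
Assume {\bf (C1)}--{\bf (C3)} and $\|c\|_{C^{2,\alpha}(X\times Y)}<\infty$ for some $\alpha\in(0,1)$. Let $f,g$ be continuous probability densities on $X,Y$, bounded away from zero and infinity. Then the optimal map $T$ from $f$ to $g$ is a homeomorphism $X\setminus\Sigma_X\to Y\setminus\Sigma_Y$, locally of class $C^{0,\beta}$ for all $\beta<1$, where $\Sigma_X,\Sigma_Y$ are relatively closed null sets.
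\end{theorem}

They also showed that $T$ is smoother off $\Sigma_X$ when the data are smoother; we do not revisit that part. Chen and Figalli \cite{CF} later obtained partial $W^{2,p}$ estimates for $C^3$ costs. Goldman and Otto \cite{GO} found a variational proof for the quadratic cost, which Goldman \cite{G} extended to continuous densities. The work closest to ours is that of Otto, Prod'homme and Ried \cite{OPR}, who used this method for general costs, with H\"older densities and H\"older continuous $D_{xy}c$. In another direction, the dimension of the singular set for the quadratic cost and smooth data is estimated in \cite{CLLLW}.

All these results require $D_{xy}c$ to be at least H\"older continuous. The purpose of this paper is to determine how much continuity is really needed. The answer couples the cost with the densities.

A \emph{modulus} is a continuous, concave, nondecreasing function $\om:[0,\infty)\to[0,\infty)$ with $\om(0)=0$. It is \emph{Dini} if $\int_0^1\om(r)\,dr/r<\infty$. We write $[F]_\om$ for the least constant $C$ such that $|F(z)-F(z')|\le C\om(|z-z'|)$, and define $C^{0,\om}$ and $C^{2,\om}$ accordingly. We say that $F$ has \emph{local modulus} $\sigma$ if every point has a neighborhood in which $[F]_\sigma\le1$. Given moduli $\om,\sigma$ and $A>0$, set
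\[
W_A(r):=\exp\Big(A\int_r^1\frac{\sigma(\varrho)}{\varrho}\,d\varrho\Big),\qquad
I_A(\om,\sigma):=\int_0^1\om(r)\,W_A(r)\,\frac{dr}r .
\]
Our first two results are regularity theorems.

\begin{theorem}\label{thm:c}
There is a constant $A=A(n)>0$ with the following property. Let $c$ satisfy {\bf (C0)}--{\bf (C3)} with $D_{xy}c\in C^{0,\om}_{\rm loc}(X\times Y)$. Let $f,g$ be positive probability densities on $X,Y$ such that $\log f$ and $\log g$ have local modulus $\sigma$. Assume that
\begin{equation}\label{eq:main}
I_A(\om,\sigma)<\infty .
\end{equation}
Then there are relatively closed null sets $\Sigma_X\subset X$ and $\Sigma_Y\subset Y$ such that the optimal map $T:X\setminus\Sigma_X\to Y\setminus\Sigma_Y$ is a homeomorphism. Locally in these sets, $T$ and its inverse satisfy
\begin{equation}\label{eq:modT}
|T(x)-T(x')|\le C\,|x-x'|\,W_A(|x-x'|).
\end{equation}
In particular they are of class $C^{0,\beta}_{\rm loc}$ for all $\beta<1$. If $\sigma$ is Dini, then $T$ is a $C^1$ diffeomorphism between these sets.
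\end{theorem}

\begin{theorem}\label{thm:M}
Let $M$ be a connected smooth $n$-manifold with a complete Riemannian metric of class $C^{2,\om}_{\rm loc}$, and let $c=d^2/2$. Let $f,g$ be positive probability densities on $M$ with finite transport cost, such that $\log f$ and $\log g$ have local modulus $\sigma$. If \eqref{eq:main} holds, then the conclusions of Theorem \ref{thm:c} hold with $X=Y=M$.
\end{theorem}

By a diagonal argument, any two continuous functions have a common local modulus. Moreover \eqref{eq:main} holds for every $\sigma$ when $\om(r)=r^\alpha$. So Theorem \ref{thm:c} contains Theorem \ref{thm:DF}. Our third result shows that when the integral diverges the singular set can be the whole domain.

\begin{theorem}\label{thm:ex}
There is a universal constant $a>0$ with the following property. Let $n\ge2$, $X=Y=(-1,1)^n$, $\eta>0$, and assume that $I_a(\om,\sigma)=\infty$. Then there are a cost satisfying {\bf (C0)}--{\bf (C3)} and a positive probability density $f$, with
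\[
\|c+x\cdot y\|_{C^{2,\om}(X\times Y)}\le\eta,\qquad[\log f]_\sigma\le1,
\]
such that the optimal map from $f$ to the uniform density does not agree a.e.\ with a continuous map on any nonempty open set. If $\om$ is not Dini, $f$ can be taken uniform as well.
\end{theorem}

Say that \emph{partial regularity holds for $(\om,\sigma)$} if $T$ is a homeomorphism outside relatively closed null sets whenever $c$ satisfies {\bf (C0)}--{\bf (C3)}, $D_{xy}c\in C^{0,\om}$, and $\log f,\log g\in C^{0,\sigma}$.

\begin{corollary}\label{cor:iff}
Let $n\ge2$. Partial regularity holds for $(\om,\sigma)$ if and only if $I_A(\om,\sigma)<\infty$ for every $A>0$. In particular:
\begin{enumerate}
\item[(i)] if $\sigma$ is Dini (for instance H\"older, or zero), it holds if and only if $\om$ is Dini;
\item[(ii)] it holds for every $\sigma$ if and only if $\om(r)=O(r^\alpha)$ for some $\alpha>0$.
\end{enumerate}
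\end{corollary}

For an intermediate example, let $\sigma(r)=|\log r|^{-\gamma}$ and $\om(r)=\exp(-|\log r|^{\beta})$ near $0$, with $\beta,\gamma\in(0,1)$. Then partial regularity holds exactly when $\beta+\gamma>1$.

We have quoted Theorem \ref{thm:DF} from the arXiv version of \cite{DF}. As we recall, the journal version has $C^2$ in place of $C^{2,\alpha}$. Theorem \ref{thm:ex} shows that the statement is false for $C^2$ costs, even with constant densities. Two points are not settled here: we do not find the best constant in \eqref{eq:main}, and our counterexamples do not come from Riemannian metrics.

The next section collects notation and standard facts. In Section \ref{sect:loc} we deduce Theorems \ref{thm:c} and \ref{thm:M} from a local result, Theorem \ref{thm:local}, and we prove the corollary. The local result is proved in Section \ref{sect:eps}, and Theorem \ref{thm:ex} in Section \ref{sect:ex}.

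\section{Notation and preliminary results}\label{sect:prelim}

For any modulus $\om$, the ratio $\om(r)/r$ is nonincreasing. Since $\sigma(0^+)=0$,
\begin{equation}\label{eq:subpower}
W_A(r)=O(r^{-\tau})\quad\text{as }r\to0,\qquad\text{for all }A,\tau>0.
\end{equation}
Replacing $\sigma(r)$ by $\sigma(\Lambda r)+\Lambda r$, with $\Lambda\ge1$, changes $W_A$ on $(0,1]$ by a bounded factor. Hence \eqref{eq:main} and \eqref{eq:modT} are unaffected by local changes of coordinates, and by multiplication of the densities by positive Lipschitz functions.

We use Kantorovich duality in the following form \cite[Theorem 5.10]{V}. Let $X,Y$ be as in Theorem \ref{thm:c} or \ref{thm:M}, let $c$ be continuous and bounded below, and let the optimal cost be finite. Then optimal plans exist. For each optimal plan $\pi$ there are functions $u,v$ with values in $\R\cup\{+\infty\}$ such that
\[
u(x)=\sup_{y\in Y}\{-c(x,y)-v(y)\},\qquad v(y)=\sup_{x\in X}\{-c(x,y)-u(x)\},
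\]
and $\pi$ is concentrated on the \emph{contact set}
\[
\Gamma:=\{G=0\},\qquad\text{where }\ G(x,y):=u(x)+v(y)+c(x,y)\ge0 .
\]
If $(x,y)\in\Gamma$ we call $x$ and $y$ \emph{partners}.

Under {\bf (C0)} the functions $u,v$ are bounded and locally Lipschitz. If $(x,y)\in\Gamma$ and $u$ is differentiable at $x$, then
\begin{equation}\label{eq:foc}
\n u(x)=-D_xc(x,y).
\end{equation}
So by {\bf (C1)} every optimal plan is induced by a map. Since the average of two optimal plans is optimal, this map $T$ is unique.

We call a pair $(\bar x,\bar y)\in\Gamma$ \emph{simple} if every sequence $(x_k,y_k)\in\Gamma$ with $x_k\to\bar x$ or $y_k\to\bar y$ converges to $(\bar x,\bar y)$.

Finally, suppose that $|D_{xy}c+\Id|\le\delta$ on a product of two balls. If $(x,y)$ and $(x',y')$ are points of $\Gamma$ in this product, then
\begin{equation}\label{eq:mono}
(x'-x)\cdot(y'-y)\ge-\delta\,|x'-x|\,|y'-y| .
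\end{equation}
Indeed, $c(x,y')+c(x',y)-c(x,y)-c(x',y')=G(x,y')+G(x',y)\ge0$, and the left side is an average of $-(x'-x)\cdot D_{xy}c\,(y'-y)$.

\section{Localization and proof of the regularity theorems}\label{sect:loc}

As in \cite{DF}, we show that near almost every pair the problem looks, in suitable coordinates, like the transport of Lebesgue measure onto itself for the cost $-x\cdot y$. Our potentials need not be semiconvex, so we cannot use Alexandrov's theorem. We use instead the Lipschitz parametrization of $\Gamma$ due to McCann, Pass and Warren \cite{MPW}.

\begin{proposition}\label{prop:loc}
In the setting of Section \ref{sect:prelim}, assume that $u,v$ are locally Lipschitz, that $\log f,\log g$ have local modulus $\sigma$, and that \eqref{eq:main} holds. Assume also that $\pi$-a.e.\ pair is simple and has a coordinate neighborhood in which $c\in C^1$ and $D_{xy}c$ is invertible and of class $C^{0,\om}$. Then the conclusions of Theorem \ref{thm:c} hold.
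\end{proposition}

\begin{proof}
$\bullet$ \textit{Step 1: $\Gamma$ has a tangent plane at $\pi$-a.e.\ pair.}
Up to a $\pi$-null set, $\Gamma$ is covered by countably many products of balls on which, after a linear change of the variable $y$, we have $|D_{xy}c+\Id|\le1/2$. In such a product \eqref{eq:mono} gives
\[
|(x'+y')-(x+y)|^2\ge\tfrac12\big(|x'-x|^2+|y'-y|^2\big)\qquad\text{on }\Gamma .
\]
Thus $x=\xi(z)$ and $y=\zeta(z)$ are Lipschitz functions of $z=x+y$. Extend them to Lipschitz maps on $\R^n$. By Rademacher's theorem and the area formula, $\xi$ maps the set where it has no invertible differential to a null set, and so does $\zeta$. The marginals of $\pi$ are absolutely continuous. Hence for $\pi$-a.e.\ $(\bar x,\bar y)$ there is an invertible matrix $L$, namely $D\zeta\,(D\xi)^{-1}$, such that
\begin{equation}\label{eq:tangent}
y-\bar y=L(x-\bar x)+o(|x-\bar x|+|y-\bar y|)\qquad\text{as }(x,y)\to(\bar x,\bar y)\text{ in }\Gamma .
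\end{equation}

\medskip\noindent
$\bullet$ \textit{Step 2: normalization.}
Fix a simple pair satisfying \eqref{eq:tangent}. For $\tau\in(0,1)$ and small $r$, all partners of points of $B_r(\bar x)$ lie in $\bar y+LB_{(1+\tau)r}$, and all partners of points of $\bar y+LB_{(1-\tau)r}$ lie in $B_r(\bar x)$. Comparing masses gives
\[
f(\bar x)=|\det L|\,g(\bar y).
\]
Let $N:=-D_{xy}c(\bar x,\bar y)$. By \eqref{eq:foc} and \eqref{eq:tangent}, for a.e.\ $x$ near $\bar x$, with partner $y$,
\[
D_xG(x,\bar y)=D_xc(x,\bar y)-D_xc(x,y)=NL(x-\bar x)+o(|x-\bar x|).
\]
So the nonnegative functions $x\mapsto r^{-2}G(\bar x+rx,\bar y)$, which vanish at $0$, converge locally uniformly to a function with gradient $NLx$. Therefore the invertible matrix $NL$ is symmetric and positive definite. Set
\[
x=\bar x+(NL)^{-1/2}x',\qquad y=\bar y+L(NL)^{-1/2}y' .
\]
In the new coordinates $D_{x'y'}c(0,0)=-\Id$, the two densities agree at $0$, and $y'-x'=o(|x'|+|y'|)$ on $\Gamma$. These are the hypotheses of Theorem \ref{thm:local}, and they are symmetric in the two variables.

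\medskip\noindent
$\bullet$ \textit{Step 3: conclusion.}
By Theorem \ref{thm:local}, each $x$ in an open neighborhood $\mathcal U$ of $\bar x$ has exactly one partner $T(x)$, and each $y$ in an open neighborhood $\mathcal V$ of $\bar y$ has exactly one partner $T^*(y)$. Both maps have the asserted regularity. Hence $T$ is a homeomorphism from the open set $\mathcal U\cap T^{-1}(\mathcal V)$ onto the open set $\mathcal V\cap(T^*)^{-1}(\mathcal U)$, with inverse $T^*$.

Let $X'$ and $Y'$ be the unions of these sets over all pairs as in Step 2. Every point of $X'$ has a unique partner, which lies in $Y'$, and conversely. So $T:X'\to Y'$ is a homeomorphism. Since $\pi(X'\times Y')=1$ and $f,g>0$, the sets $\Sigma_X:=X\setminus X'$ and $\Sigma_Y:=Y\setminus Y'$ are null.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:c}]
It suffices to show that $(\bar x,\bar y)\in\Gamma$ is simple if $u$ is differentiable at $\bar x$ and $v$ at $\bar y$. Let $(x_k,y_k)\in\Gamma$ with $x_k\to\bar x$, and let $p$ be a limit point of the bounded sequence $p_k:=-D_xc(\bar x,y_k)$. We have $u(x)\ge u(x_k)+c(x_k,y_k)-c(x,y_k)$. By the equicontinuity in {\bf (C0)}, this gives in the limit
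\[
u(x)\ge u(\bar x)+p\cdot(x-\bar x)+o(|x-\bar x|).
\]
Hence $p_k\to\n u(\bar x)=-D_xc(\bar x,\bar y)$. The map $D_xc(\bar x,\cdot)$ is injective by {\bf (C1)} and a local diffeomorphism by {\bf (C3)}, so $y_k\to\bar y$. The case $y_k\to\bar y$ is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:M}]
We check the hypotheses of Proposition \ref{prop:loc}. For smooth metrics the facts below are in \cite{CMS,FF,FG}; we include the arguments because our metric is less regular.

By \eqref{eq:subpower} we may replace $\om(r)$ by $\om(r)+r$. The geodesic vector field is of class $C^{1,\om}_{\rm loc}$, and by Gronwall's lemma so is its flow. Let $\gamma:[0,1]\to M$ be a geodesic from $y$ to $x'$, with energy $\E(\gamma)=|\dot\gamma|^2/2$ and final momentum $p$. Displace its last piece linearly in a chart and expand the energy to second order. This gives
\begin{equation}\label{eq:upper}
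c(x,y)\le\E(\gamma)+p\cdot(x-x')+C|x-x'|^2\qquad\text{for $x$ near $x'$},
\end{equation}
uniformly for $(x',p)$ in compact sets.

\medskip\noindent
$\bullet$ \textit{Step 1: the potentials.}
Since $f,g>0$, the functions $u,v$ are finite a.e. Given a compact set $K$, choose finitely many points $x_i$ with $u(x_i)<\infty$ such that every point within distance $1$ of $K$ is within distance $1/2$ of some $x_i$. If $x\in K$ and $d(x,y)\ge1$, then $d(x_i,y)\le d(x,y)-1/2$ for some $i$. Thus
\[
-c(x,y)-v(y)\le u(x_i)+c(x_i,y)-c(x,y)\le u(x_i)-\tfrac12d(x,y)+\tfrac18 .
\]
Since $u$ is bounded below on $K$, the supremum defining $u$ on $K$ can be restricted to a compact set, which contains all partners of points of $K$. On that set $-v\le u(x_1)+c(x_1,\cdot)$ is bounded above. So $u$ is finite, locally Lipschitz and, by \eqref{eq:upper}, locally semiconvex. The same holds for $v$.

\medskip\noindent
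$\bullet$ \textit{Step 2: simple pairs.}
For $\pi$-a.e.\ $(\bar x,\bar y)$, the function $u$ is twice differentiable at $\bar x$ and $v$ is differentiable at $\bar y$. Put $p:=-Du(\bar x)$. For any partner $y$ of $\bar x$, the inequality $G\ge0$ gives
\begin{equation}\label{eq:lower}
c(x,y)\ge c(\bar x,y)+p\cdot(x-\bar x)-C|x-\bar x|^2\qquad\text{for $x$ near $\bar x$}.
\end{equation}
By \eqref{eq:upper}, every minimizing geodesic from $y$ to $\bar x$ has final momentum $p$. So $\bar y$ is the only partner of $\bar x$, and they are joined by a unique minimizing geodesic. Likewise $\bar x$ is the only partner of $\bar y$. Since $\Gamma$ is closed, Step 1 shows that the pair is simple.

\medskip\noindent
$\bullet$ \textit{Step 3: no conjugate points.}
Let $w$ be the initial velocity of the minimizing geodesic from $\bar y$ to $\bar x$. Suppose that $d(\exp_{\bar y})_w\xi=0$ with $\xi\ne0$. Let $\gamma_s$ be the geodesic from $\bar y$ with initial velocity $w+s\xi$, and let $x_s,p_s$ be its endpoint and final momentum. These are $C^1$ in $s$, with $\dot x_0=0$. Also $p':=\dot p_0\ne0$, because the flow is a diffeomorphism. The first variation formula $\frac d{ds}\E(\gamma_s)=p_s\cdot\dot x_s$ gives
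\[
\E(\gamma_s)=c(\bar x,\bar y)+p\cdot(x_s-\bar x)+o(s^2).
\]
Combine \eqref{eq:lower} with \eqref{eq:upper} for $\gamma_s$, at the point $x=x_s-\tau sp'$. We get $0\le(-\tau+2C\tau^2)|p'|^2s^2+o(s^2)$, which is false for small $\tau>0$.

So $d(\exp_{\bar y})_w$ is invertible. By compactness, minimizing geodesics between $y$ near $\bar y$ and $x$ near $\bar x$ have initial velocity near $w$. By the inverse function theorem this velocity is a $C^{1,\om}$ function $w(x,y)$ with $D_xw$ invertible. Then $c=|w(x,y)|^2/2$ is $C^1$, and $-D_yc$ is the covector dual to $w(x,y)$. Hence $D_{xy}c$ is invertible and of class $C^{0,\om}$ near $(\bar x,\bar y)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:iff}]
Since $I_A(\om,\lambda\sigma)=I_{\lambda A}(\om,\sigma)$, the equivalence follows from Theorems \ref{thm:c} and \ref{thm:ex}. If $\sigma$ is Dini then $W_A$ is bounded, which gives (i). The ``if'' part of (ii) follows from \eqref{eq:subpower}.

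If $\om$ is not $O(r^\alpha)$ for any $\alpha>0$, choose $r_k\in(0,1)$ with $r_{k+1}<r_k/2$ and $\om(r_k)\ge r_k^{1/k}$. Take a modulus $\sigma$ with $\sigma(r_k)\ge1/k$, for instance a least concave majorant. On $[r_k/2,r_k]$ we have $W_1\ge r_k^{-1/k}$ and $\om\ge\om(r_k)/2$, so $\om W_1\ge1/2$. Hence $I_1(\om,\sigma)=\infty$.
\end{proof}

\section{Harmonic approximation and local regularity}\label{sect:eps}

We follow the scheme of Goldman and Otto \cite{GO} (see also \cite{G,OPR}): an $L^\infty$ bound, approximation of the displacement by a harmonic gradient, and iteration under affine changes of variables. We prove the approximation directly from the inequality $G\ge0$. It uses only the size of $D_{xy}c+\Id$, and the resulting error is linear in that size.

Condition \eqref{eq:main} arises as follows. The eccentricity of the changes of variables can grow like a power of $W_1$, and the oscillation of $D_{xy}c$ is amplified by this eccentricity. The amplified errors must be summable.

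A \emph{$\delta$-configuration} is a pair $(G,\pi)$ with the following properties.
\begin{itemize}
\item $G=u(x)+v(y)+c(x,y)\ge0$ on $B_4\times B_4$, where $u,v$ are locally Lipschitz, $c\in C^1$, $D_{xy}c$ is continuous, and $|D_{xy}c+\Id|\le\delta$.
\item $\pi$ is a measure on $B_4\times B_4$ concentrated on $\Gamma=\{G=0\}$. Its marginals have densities $f,g$ that are at most $1+\delta$ in $B_4$ and at least $1-\delta$ in $B_3$.
\end{itemize}
Its \emph{excess} is $E:=\int|x-y|^2\,d\pi$. In the next three lemmas, $C$ denotes dimensional constants.

\begin{lemma}\label{lem:Linf}
For every $\lambda>0$ there is $E_\lambda>0$ such that, in any $\delta$-configuration with $\delta\le1/2$ and $E\le E_\lambda$, we have $|x-y|\le\lambda$ for all $(x,y)\in\Gamma$ with $x\in B_2$ or $y\in B_2$.
\end{lemma}

\begin{proof}
By symmetry, suppose that $x\in B_2$ and $|y-x|>\lambda$. Set $\nu:=(y-x)/|y-x|$ and $\ell:=\min\{\lambda,1\}/2$. The ball $B':=B_{\ell/10}(x+\ell\nu)$ lies in $B_3$, so $\pi(B'\times B_4)\ge|B'|/2$. If $E_\lambda$ is small, there is $(x',y')\in\Gamma$ with $x'\in B'$ and $|y'-x'|\le\ell/10$. Then
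\[
|(x'-x)-\ell\nu|\le\ell/10,\qquad\big|(y-y')-(|y-x|-\ell)\nu\big|\le\ell/5,\qquad|y-x|-\ell\ge\ell .
\]
So $x'-x$ and $y-y'$ are nonzero and form an angle smaller than $\pi/3$. This contradicts \eqref{eq:mono}.
\end{proof}

\begin{lemma}\label{lem:harm}
For every $\lambda>0$ there is $\kappa\in(0,1/2)$ such that the following holds. If a $\delta$-configuration satisfies $\e:=\sqrt E+\delta/\kappa\le\kappa$, then there is a harmonic function $h$ in $B_2$ with
\[
\int_{B_2}|\n h|^2\le C\e^2,\qquad\int_{B_1\times B_4}|y-x-\n h(x)|^2\,d\pi\le\lambda\e^2 .
\]
\end{lemma}

\begin{proof}
The case $\e=0$ is trivial. Arguing by contradiction, it suffices to consider a sequence of configurations with $E\le\e^2$, $\e\to0$ and $\delta=o(\e)$, and to find $h$ along a subsequence. We omit the index.

\medskip\noindent
$\bullet$ \textit{Step 1: compactness.}
The function $b(x,y):=c(x,y)-c(x,0)-c(0,y)+c(0,0)+x\cdot y$ satisfies $|D_xb|,|D_yb|\le4\delta$. With $R(x,y):=b(x,y)-b(x,x)$ we can write
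\[
G(x,y)=U(x)+V(y)+\tfrac12|x-y|^2+R(x,y),\qquad|DR|\le C\delta,\quad|R|\le C\delta|x-y|,
\]
where $U,V$ are locally Lipschitz. Since $G$ attains its minimum on $\Gamma$,
\begin{equation}\label{eq:disp}
y-x=\n U(x)+O(\delta)=-\n V(y)+O(\delta)\qquad\pi\text{-a.e.}
\end{equation}
Hence $\|\n U\|_{L^2(B_2)}+\|\n V\|_{L^2(B_2)}\le C\e$.

By Lemma \ref{lem:Linf}, $|x-y|=o(1)$ uniformly for pairs in $\Gamma$ with $x\in B_2$ or $y\in B_2$. In particular, pairs with one entry in a fixed compact subset of $B_2$ eventually lie in $B_2\times B_2$.

Moving a constant from $U$ to $V$, assume that $U$ has mean zero in $B_2$. On $\Gamma$ we have $|U(x)+V(y)|\le C(|x-y|^2+\delta^2)$. Integrating this over $B_1\times B_4$ and using Poincar\'e's inequality, we see that the mean of $V$ in $B_2$ is $O(\e)$. So, along a subsequence, $U/\e\to h_0$ and $V/\e\to h_1$, weakly in $H^1(B_2)$ and strongly in $L^2(B_2)$. Moreover $\|\n h_0\|_{L^2(B_2)}\le C$.

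\medskip\noindent
$\bullet$ \textit{Step 2: $h_0$ is harmonic and $h_1=-h_0$.}
Let $\varphi\in C_c^\infty(B_2)$. By Taylor's formula and \eqref{eq:disp},
\[
O(\delta)=\int\varphi\,(g-f)=\int\big(\varphi(y)-\varphi(x)\big)\,d\pi=\int\n\varphi\cdot\n U+O(\delta+\e^2).
\]
Dividing by $\e$, we find that $h_0$ is harmonic. Next, since $\int\varphi(x)G\,d\pi=0$ and $\delta\e=o(\e^2)$,
\begin{equation}\label{eq:id}
\int\varphi\,(U+V)+\int\big(\varphi(x)-\varphi(y)\big)V(y)\,d\pi+\frac12\int\varphi(x)|x-y|^2\,d\pi=o(\e^2).
\end{equation}
The second and third terms are $O(\e^2)$. Dividing by $\e$ gives $h_1=-h_0$.

\medskip\noindent
$\bullet$ \textit{Step 3: strong convergence.}
Take $\varphi\ge0$ with $\varphi=1$ in $B_1$, and set
\[
J:=\int\varphi|\n h_0|^2=-\int h_0\n\varphi\cdot\n h_0 .
\]
In the second term of \eqref{eq:id}, write $\varphi(x)-\varphi(y)=\n\varphi(y)\cdot(x-y)+o(1)|x-y|$. By \eqref{eq:disp}, this term equals
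\[
\int V\,\n\varphi\cdot\n V+o(\e^2)=-\e^2J+o(\e^2).
\]
To bound the first term, integrate the inequality $G(x,x+\e\n h_0(x))\ge0$ against $\varphi$:
\[
\int\varphi(x)\big(U(x)+V(x+\e\n h_0(x))\big)\,dx\ge-\tfrac12\e^2J+o(\e^2).
\]
On the other hand,
\[
\int\varphi\,\big(V(x+\e\n h_0)-V(x)\big)\,dx=\e\int_0^1\!\!\int\varphi\,\n h_0\cdot\n V(x+t\e\n h_0)\,dx\,dt=-\e^2J+o(\e^2).
\]
For the last equality, change variables by $x\mapsto x+t\e\n h_0(x)$, which tends to the identity in $C^1$ near $\spt\varphi$, and use $\n V/\e\rightharpoonup-\n h_0$.

Thus $\int\varphi(U+V)\ge\frac12\e^2J+o(\e^2)$, and \eqref{eq:id} yields
\[
\int\varphi(x)|x-y|^2\,d\pi\le\e^2J+o(\e^2).
\]
Expanding the square and using \eqref{eq:disp} once more,
\[
\int\varphi(x)\,|y-x-\e\n h_0(x)|^2\,d\pi\le\e^2(J-2J+J)+o(\e^2)=o(\e^2).
\]
So $h:=\e h_0$ has the required properties.
\end{proof}

\begin{lemma}\label{lem:step}
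There are dimensional constants $\theta\in(0,1/10)$, $\kappa,\e_*\in(0,1)$ and $C_1$ such that the following holds. If a $\delta$-configuration satisfies $\e:=\sqrt E+\delta/\kappa\le\e_*$, then there are $w\in\R^n$ and a symmetric trace-free matrix $S$, with $2|S|\le C_1\e\le\log2$, such that the coordinates
\[
x=\theta e^{-S}x',\qquad y=w+\theta e^{S}y'
\]
have the following properties.
\begin{enumerate}
\item[(a)] The set $\{x',y'\in B_4\}$ is contained in $B_1\times B_1$. It contains every pair of $\Gamma$ with $x'\in B_3$ or $y'\in B_3$.
\item[(b)] $\displaystyle\theta^{-n}\int_{\{x',y'\in B_4\}}|x'-y'|^2\,d\pi\le\e^2/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\kappa$ and $h$ from Lemma \ref{lem:harm}, with $\lambda$ to be chosen and $\e_*\le\kappa$. Set $w:=\n h(0)$ and $S:=D^2h(0)/2$. Interior estimates for harmonic functions give $|w|+|S|\le C\e$ and $|\n h(x)-w-2Sx|\le C\e|x|^2$ in $B_1$. The inclusion in (a) holds if $\e_*$ is small. We have
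\begin{equation}\label{eq:newdisp}
y'-x'=\theta^{-1}e^{-S}\big(y-w-e^{2S}x\big).
\end{equation}
For $x'\in B_4$ this gives $|y'-x'|\le C\theta^{-1}|y-x-\n h(x)|+C\theta\e+C\e^2$. So the left side of (b) is at most
\[
C\big(\theta^{-n-2}\lambda+\theta^2+\e^2\big)\e^2 .
\]
Choosing first $\theta$, then $\lambda$, then $\e_*$ small, we obtain (b).

Finally, let $(x,y)\in\Gamma$ with $x'\in B_3$ or $y'\in B_3$. By \eqref{eq:newdisp}, $|y'-x'|\le C\theta^{-1}(|y-x|+\e)$. By Lemma \ref{lem:Linf} this is less than $1$ if $\e_*$ is small, which completes (a).
\end{proof}

We can now fix the constant in Theorem \ref{thm:c}:
\[
A_0:=\frac{4C_1}{\kappa\log2},\qquad A:=2A_0 .
\]

\begin{theorem}\label{thm:local}
In the setting of Section \ref{sect:prelim}, let $(0,0)\in\Gamma$ be a simple pair, written in local coordinates. Assume that near it $u,v$ are Lipschitz, $c\in C^1$, $D_{xy}c\in C^{0,\om}$, and $[\log f]_\sigma,[\log g]_\sigma\le1$. Assume also \eqref{eq:main}, and that
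\[
D_{xy}c(0,0)=-\Id,\qquad f(0)=g(0),\qquad y-x=o(|x|+|y|)\ \text{ as }(x,y)\to(0,0)\text{ in }\Gamma .
\]
Then every $x$ near $0$ has exactly one partner $T(x)$, and $T$ satisfies \eqref{eq:modT} near $0$. If $\sigma$ is Dini, then $T$ is $C^1$ near $0$.
\end{theorem}

\begin{proof}
Let $r>0$ be small. Since the pair is simple, all partners of points of $B_r$ lie in a small fixed closed ball. Almost every point has a partner and $\Gamma$ is closed, so every point of $B_r$ has one. Fix $(x_0,y_0)\in\Gamma$ with $x_0\in B_r$. Below, $o(1)$ refers to $r\to0$ and is uniform in $(x_0,y_0)$. We write $W:=W_{A_0}$.

\medskip\noindent
$\bullet$ \textit{Step 1: the changes of variables.}
Set
\[
N:=-D_{xy}c(x_0,y_0)=\Id+o(1),\qquad\mu:=\Big(\frac{g(y_0)}{f(x_0)\det N}\Big)^{1/n}=1+o(1).
\]
We shall construct points $y_k$ and matrices $P_k$ with $\det P_k=1$, starting from $y_0$ and $P_0=\Id$. They define coordinates
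\[
x=x_0+r\theta^k\mu P_kx',\qquad y=y_k+r\theta^kN^{-1}P_k^{-T}y',
\]
and the \emph{window} $\mathcal W_k:=\{x',y'\in B_4\}$. In these coordinates, let $G_k$ and $\pi_k$ be the restrictions to $\mathcal W_k$ of
\[
\frac{G}{\mu r^2\theta^{2k}}\qquad\text{and}\qquad\frac{\pi}{f(x_0)(\mu r\theta^k)^n}.
\]
Let $E_k$ be the excess of $\pi_k$, and put $K_k:=|P_k|\,|P_k^{-1}|$ and $\rho_k:=20\,r\,2^{-k}$. We shall prove by induction that
\begin{gather}
\text{every pair of $\Gamma$ with $x'\in B_3$ or $y'\in B_3$ lies in $\mathcal W_k$},\label{eq:H1}\\
K_k\le\min\{2^k,\,3W(2\rho_k)\}.\label{eq:H2}
\end{gather}

We first note what these two properties imply. By \eqref{eq:H1}, $\mathcal W_k$ contains $(x_0,y_0)$. By \eqref{eq:H2}, its diameter is at most $\rho_k$. The mixed derivative of the rescaled cost is
\[
-\Id+P_k^T\big(D_{xy}c-D_{xy}c(x_0,y_0)\big)N^{-1}P_k^{-T}.
\]
By the choice of $\mu$, the marginals of $\pi_k$ are at most $f(x)/f(x_0)$ and $g(y)/g(y_0)$, and by \eqref{eq:H1} equality holds in $B_3$. Hence $(G_k,\pi_k)$ is a $\delta_k$-configuration with
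\[
\delta_k:=C_0K_k\,\om(\rho_k)+2\sigma(\rho_k),\qquad C_0:=2[D_{xy}c]_\om .
\]
Furthermore, since $\om$ is nondecreasing and $W$ is nonincreasing, \eqref{eq:main} gives
\begin{equation}\label{eq:sum}
\sum_{j\ge0}\om(\rho_j)W(2\rho_j)\le\frac1{\log2}\int_0^{2\rho_0}\om(\varrho)W(\varrho)\,\frac{d\varrho}\varrho=o(1).
\end{equation}
So \eqref{eq:H2} implies $\delta_k\le\kappa\e_*/2$ for small $r$, independently of $k$.

\medskip\noindent
$\bullet$ \textit{Step 2: the induction.}
Together with \eqref{eq:H1} and \eqref{eq:H2} we prove that $\e_k:=\sqrt{E_k}+\delta_k/\kappa\le\e_*$.

For $k=0$, the hypotheses give $|x'-y'|=o(1)$ for all pairs of $\Gamma$ with $x'\in B_4$ or $y'\in B_4$. So $E_0=o(1)$, and the three claims hold for small $r$.

Assume that they hold up to $k$. Lemma \ref{lem:step} applied to $(G_k,\pi_k)$ gives $w_k$ and $S_k$, and we set
\[
P_{k+1}:=P_ke^{-S_k},\qquad y_{k+1}:=y_k+r\theta^kN^{-1}P_k^{-T}w_k .
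\]
Property \eqref{eq:H1} for $k+1$ follows from \eqref{eq:H1} for $k$ and part (a) of the lemma. Also $K_{k+1}\le e^{C_1\e_k}K_k\le2^{k+1}$. Part (b) gives $\sqrt{E_{j+1}}\le\e_j/2$ for $j\le k$, whence
\[
\sum_{j\le k}\e_j\le2\sqrt{E_0}+\frac2\kappa\sum_{j\le k}\delta_j .
\]
We use \eqref{eq:H2}, \eqref{eq:sum} and the bound $\sigma(\rho_j)\log2\le\int_{\rho_j}^{2\rho_j}\sigma(\varrho)\,d\varrho/\varrho$ to get
\[
\log K_{k+1}\le C_1\sum_{j\le k}\e_j\le o(1)+\frac{4C_1}\kappa\sum_{j\le k}\sigma(\rho_j)\le o(1)+\log W(\rho_k),
\]
where $o(1)$ does not depend on $k$. As $\rho_k=2\rho_{k+1}$, this proves \eqref{eq:H2} for $k+1$ when $r$ is small. Finally,
\begin{equation}\label{eq:rec}
\e_{k+1}\le\e_k/2+\delta_{k+1}/\kappa\le\e_* .
\end{equation}

\medskip\noindent
$\bullet$ \textit{Step 3: the modulus of continuity.}
Now fix $r$, and set $d_k:=r\theta^k/(3W(2\rho_k))$, which decreases to $0$. Let $(x,y)\in\Gamma$ and $d:=|x-x_0|$. If $d\le d_k$, then $x'\in B_2$ in the $k$-th coordinates, so $(x,y)\in\mathcal W_k$ and
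\[
|y-y_0|\le Cr\theta^kK_k\le Cr\theta^kW(2\rho_k).
\]
For $d=0$ this holds for all $k$, so $y_0$ is the only partner of $x_0$. If $d_{k+1}<d\le d_k$, then $r\theta^k\le CdW(\rho_k)$ and $d\le\rho_k$. Hence $|y-y_0|\le CdW(d)^2=CdW_A(d)$, which is \eqref{eq:modT}.

\medskip\noindent
$\bullet$ \textit{Step 4: the Dini case.}
If $\sigma$ is Dini, then $W$ is bounded. By \eqref{eq:sum} and \eqref{eq:rec}, $\e_k$ is bounded by a summable sequence independent of $x_0$. So the matrices
\[
L_k:=\mu^{-1}N^{-1}P_k^{-T}P_k^{-1}
\]
converge to some $L(x_0)$, uniformly in $x_0$. Let $d_{k+1}<|x-x_0|\le d_k$, so that $|x-x_0|$ is comparable to $\theta^k$. Apply Lemma \ref{lem:Linf} in $\mathcal W_k$ to the pairs $(x,T(x))$ and $(x_0,y_0)$. It gives
\[
|T(x)-T(x_0)-L_k(x-x_0)|\le\lambda_k|x-x_0|,
\]
with $\lambda_k\to0$ independent of $x_0$. Thus $T$ is differentiable uniformly in $x_0$, and hence it is of class $C^1$.
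\end{proof}

\section{Optimal maps with a dense set of discontinuities}\label{sect:ex}

We work first in the plane, with $Q:=(-1,1)^2$ and costs of the form
\begin{equation}\label{eq:cb}
c(x,y)=-x\cdot y+b(y_1,x_2).
\end{equation}
Here $-D_xc=(y_1,\,y_2-\partial_2b(y_1,x_2))$ and $-D_yc=(x_1-\partial_1b(y_1,x_2),\,x_2)$. So {\bf (C0)}--{\bf (C3)} hold for every $b\in C^2(\overline Q)$.

The idea is to take partial Legendre transforms and parametrize the plan by $z=(s,t):=(y_1,x_2)$. For uniform densities, the density $m$ of the plan in these variables formally solves the linear equation $\Delta m=b_{sstt}$, and the map tears where $m$ vanishes. At each scale $r$ we shall lower $m$ by a multiple of $\om(r)$ using the cost, and by a fraction of its value using the density. When $I_a=\infty$, finitely many scales bring $m$ to zero. The building blocks are truncated harmonic polynomials, as in the classical examples of functions with continuous Laplacian and unbounded Hessian (cf.\ \cite[Problem 4.9]{GT}).

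Let $H(s,t):=(s^2-t^2)/2$. A triple $(p,q,f)$ of smooth functions on $\overline Q$, with $f>0$, is \emph{admissible} if $p=H$ and $q=-H$ near $\partial Q$, and
\[
p_{ss}\ge0,\qquad q_{tt}=(f\circ\Phi)\,p_{ss},\qquad\text{where }\Phi(s,t):=(p_s(s,t),t).
\]
We associate with it $b:=p+q$, the cost \eqref{eq:cb}, the map $\Psi(s,t):=(s,q_t(s,t))$, and the functions
\begin{equation}\label{eq:uv}
u(x):=\max_{|s|\le1}\{x_1s-p(s,x_2)\},\qquad v(y):=\max_{|t|\le1}\{y_2t-q(y_1,t)\}.
\end{equation}

\begin{lemma}\label{lem:model}
For an admissible triple we have $u+v+c\ge0$. The measure $\pi:=(\Phi,\Psi)_\sharp(q_{tt}\,dz)$ has marginals $f\,dx$ and $dy$, and it is concentrated on $\{u+v+c=0\}$.
\end{lemma}

\begin{proof}
Taking $s=y_1$ and $t=x_2$ in \eqref{eq:uv} gives the inequality. Since $p$ is convex in $s$ and $q$ is convex in $t$, equality holds at $(x,y)=(\Phi(z),\Psi(z))$. The maps $s\mapsto p_s$ and $t\mapsto q_t$ are nondecreasing from $[-1,1]$ onto itself. Therefore $\Phi_\sharp(p_{ss}\,dz)=dx$ and $\Psi_\sharp(q_{tt}\,dz)=dy$, which gives the marginals.
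\end{proof}

We record three elementary facts.
\begin{enumerate}
\item[(F1)] If $|F|\le m$ and $|DF|\le m/r$ on $\R^2$, then $[F]_\om\le2m/\om(r)$, by concavity of $\om$.
\item[(F2)] If at each point at most one of the functions $F_j$ is nonzero, then $[\sum_jF_j]_\om\le2\sup_j[F_j]_\om$.
\item[(F3)] Let $p_{ss}>0$ on the closure of a disc $D\Subset Q$. Modify $p,q$ in a compact subset of $D$, keeping $p_{ss}\ge0$. By monotonicity of $p_s$ on horizontal lines, $\Phi(D)$ is unchanged and no point outside $D$ is mapped into it. If the new $p_{ss}$ and $q_{tt}$ are positive in $D$, we recover an admissible triple by setting $f:=(q_{tt}/p_{ss})\circ\Phi^{-1}$ in $\Phi(D)$.
\end{enumerate}

The main step is to create one tear with a small change of the data. When $\sigma\equiv0$, the condition $[\log f]_\sigma<1$ below means that $f\equiv1$.

\begin{proposition}\label{prop:tear}
There is a universal $a>0$ such that the following holds. Assume that $I_a(\om,\sigma)=\infty$, and that $\sigma$ is either zero or not Dini. Let $(p,q,f)$ be admissible, with $|\log f|<1/2$ and $[\log f]_\sigma<1$. Let $D\Subset Q$ be a disc with $p_{ss}>0$ on $\overline D$, and let $\eta>0$. Then there is an admissible triple $(\tilde p,\tilde q,\tilde f)$ such that:
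\begin{enumerate}
\item[(i)] $(\tilde p,\tilde q)=(p,q)$ outside a compact subset of $D$, and $\tilde p_{ss}=0$ on an open square contained in $D$;
\item[(ii)] $[\log\tilde f]_\sigma<1$;
\item[(iii)] $\|\tilde p-p\|_\infty+\|\tilde q-q\|_\infty+\|\log\tilde f-\log f\|_\infty+\|\tilde b-b\|_{C^{2,\om}}\le\eta$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:subpower}, $\om(r)/r\to\infty$ as $r\to0$. Also $\sigma(r)/r\to\infty$, unless $\sigma\equiv0$.

Take the center of $D$ as origin, and let $f_0:=f(\Phi(0))$. Replacing $t$ and $x_2$ by $\sqrt{f_0}\,t$ and $\sqrt{f_0}\,x_2$, and $f$ by $f/f_0$, preserves the relation $q_{tt}=(f\circ\Phi)p_{ss}$. It distorts distances by a factor less than $2$. In these variables $p_{ss}(0)=q_{tt}(0)=:m_0>0$.

Let $D_r$ be the disc of radius $r$ about $0$. Fix $\chi\in C_c^\infty(D_1)$ with $\chi=1$ near $\overline D_{1/2}$, and put $\chi_r:=\chi(\cdot/r)$. We say that the triple is \emph{flat in $D_r$ with parameter $m>0$} if, in $D_r$, $p$ and $q$ are quadratic polynomials with $p_{ss}=q_{tt}=m$. In that case $f=1$ in $\Phi(D_r)$.

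All changes will take place in a small disc $D_\rho$. Constants $C$ are universal, while $C'$ may depend on the given triple but not on $\rho$.

\medskip\noindent
$\bullet$ \textit{Step 1: flattening.}
Let $R$ and $S$ be the remainders in the second order Taylor expansions of $p$ and $q$ at $0$. Define
\[
\beta(s,t):=\int_0^t(t-t')R(s,t')\,dt'+\int_0^s(s-s')\big(S(s',0)+tS_t(s',0)\big)\,ds',\qquad w:=S-\beta_{ss}.
\]
These functions are smooth, with $\beta=O(|z|^5)$, $w=O(|z|^3)$ and $\beta_{tt}=R$. Moreover $w=w_t=0$ on $\{t=0\}$, and $w_{tt}=q_{tt}-p_{ss}$. Replace $p$ and $q$ by
\[
p-(\chi_\rho\beta)_{tt},\qquad q-(\chi_\rho\beta)_{ss}-\chi_\rho w,
\]
and redefine $f$ by (F3). The new triple is flat in $D_{\rho/2}$ with parameter $m_0$.

The changes in $p$ and $q$ are at most $C'\rho$ in $C^2$ and at most $C'$ in $C^3$. By (F1), the change in $b$ tends to $0$ in $C^{2,\om}$ as $\rho\to0$. If $f\equiv1$, then $w\equiv0$ and $f$ does not change. Otherwise the change in $\log f$ is $C'$-Lipschitz and is supported in a set of diameter at most $C'\rho$. By (F1), its supremum and its $\sigma$-seminorm tend to $0$ with $\rho$.

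\medskip\noindent
$\bullet$ \textit{Step 2: three moves.}
Suppose that the triple is flat in $D_r$ with parameter $m$.

\smallskip
\emph{The cost move, with amplitude $e>0$.} The polynomial $P:=(s^4-6s^2t^2+t^4)/24$ is harmonic, and $P_{ss}=H=-P_{tt}$. With $\beta:=e\chi_rP$, add $\beta_{tt}$ to $p$ and $\beta_{ss}$ to $q$. Then $p_{ss}=q_{tt}=m+\beta_{sstt}$ in $D_r$. This is positive if $m\ge C_*e$, for a universal $C_*\ge2$. So the triple remains admissible with the same $f$, and it is flat in $D_{r/2}$ with parameter $m-e$. The change in $b$ is $\Delta\beta$. It is supported in $D_r\setminus D_{r/2}$, with $C^2$ norm at most $Ce$ and third derivatives at most $Ce/r$.

\smallskip
\emph{The density move, with small amplitude $\tau\ge0$.} Subtract $\tau m\chi_rH$ from $p$ and add it to $q$, so that $b$ does not change. In $D_r$,
\[
p_{ss}=m\big(1-\tau(\chi_rH)_{ss}\big),\qquad q_{tt}=m\big(1+\tau(\chi_rH)_{tt}\big).
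\]
Redefine $f$ by (F3). The new triple is flat in $D_{r/2}$ with parameter $(1-\tau)m$. The change $\psi$ in $\log f$ vanishes outside $\Phi(D_r)\setminus\Phi(D_{r/2})$. Since $|D\Phi^{-1}|\le C(1+m+|p_{st}(0)|)/m$ there,
\begin{equation}\label{eq:psi}
|\psi|\le C\tau,\qquad|D\psi|\le\frac{C\tau}r\cdot\frac{1+m+|p_{st}(0)|}m .
\end{equation}
Neither of these two moves changes $p_{st}(0)$.

\smallskip
\emph{The tearing move.} Fix $\phi\in C_c^\infty((-1/2,1/2))$ with $|\phi''|\le1$ and $\phi''=1$ near $0$. (Integrate twice an even function of mean zero with these properties.) With $\beta:=-mr^4\phi(s/r)\phi(t/r)$, add $\beta_{tt}$ to $p$ and $\beta_{ss}$ to $q$. In $D_r$,
\[
p_{ss}=q_{tt}=m\big(1-\phi''(s/r)\,\phi''(t/r)\big)\ge0,
\]
and this vanishes on a square around $0$. The triple remains admissible with the same $f$. The change in $b$ is supported in $D_r$, with $C^2$ norm at most $Cm$ and third derivatives at most $Cm/r$.

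\medskip\noindent
$\bullet$ \textit{Step 3: the iteration stops.}
Let $\tau_*>0$ be a small universal constant, fixed in Step 4, and let $\eta'>0$. Set
\[
a:=\frac{\tau_*}{\log16},\qquad r_j:=4^{-j}\rho/2,\qquad e_j:=\eta'\om(r_j),\qquad\tau_j:=\tau_*\sigma(r_j^2).
\]
Suppose that the triple is flat in $D_{r_j}$ with parameter $m_j$, as it is for $j=0$. If $m_j<C_*e_j$, we perform the tearing move in $D_{r_j}$ and stop. Otherwise we perform the cost move in $D_{r_j}$ with amplitude $e_j$, and then the density move in $D_{r_j/2}$ with amplitude $\tau_j$. The result is flat in $D_{r_{j+1}}$ with parameter
\[
m_{j+1}=(1-\tau_j)(m_j-e_j)>0 .
\]

Assume that we never stop, and let $\Pi_j:=\prod_{i<j}(1-\tau_i)$. Then $m_{j+1}/\Pi_{j+1}=m_j/\Pi_j-e_j/\Pi_j$, so $\sum_je_j/\Pi_j\le m_0$. On the other hand,
\[
\frac1{\Pi_j}\ge\exp\Big(\tau_*\sum_{i<j}\sigma(r_i^2)\Big)\ge\exp\Big(a\int_{r_j^2}^{r_0^2}\frac{\sigma(\varrho)}\varrho\,d\varrho\Big)=\frac{W_a(r_j^2)}{W_a(r_0^2)} .
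\]
For small $\rho$ we have $r_j^2\le r_{j+1}$, hence $\om W_a\le\om(r_j)W_a(r_j^2)$ on $[r_{j+1},r_j]$. Therefore
\[
\int_0^{r_0}\om(r)W_a(r)\,\frac{dr}r\le(\log4)\,W_a(r_0^2)\sum_j\frac{\om(r_j)}{\Pi_j}<\infty,
\]
contrary to the hypothesis. So we stop after finitely many moves, with an admissible triple satisfying (i).

\medskip\noindent
$\bullet$ \textit{Step 4: the size of the perturbation.}
The changes in $b$ made in Step 3 have disjoint supports. The one made at stage $j$ has $C^2$ norm at most $Ce_j$ and third derivatives at most $Ce_j/r_j$. This includes the tearing move, by the stopping rule. By (F1) and (F2), their sum has $C^{2,\om}$ norm at most $C\eta'$ when $\rho$ is small. We fix $\eta'$ so that this is at most $\eta/2$ in the original variables. The changes in $p$ and $q$ are at most $C'\rho^2$ in total.

Let $\psi_j$ be the change in $\log f$ at stage $j$. The corresponding density move starts from a parameter $m=m_j-e_j\in[e_j,m_0]$. Since $\om(r)/r\to\infty$, for small $\rho$ the bound \eqref{eq:psi} gives
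\[
|\psi_j|\le C\tau_j,\qquad|D\psi_j|\le\frac{C'\tau_j}{r_je_j}\le\frac{\tau_j}{r_j^2}\qquad\text{for all }j .
\]
So $[\psi_j]_\sigma\le C\tau_*$ by (F1). (If $\sigma\equiv0$, then $\psi_j=0$.) By (F3), at most one $\psi_j$ is nonzero at each point. We now fix $\tau_*$ universally small. By (F2) and Step 1, the total change $\psi:=\log\tilde f-\log f$ then satisfies, in the original variables and for small $\rho$,
\[
[\psi]_\sigma\le\tfrac12,\qquad\text{and}\qquad\|\psi\|_\infty\to0\ \text{ as }\rho\to0 .
\]
This proves (iii) for small $\rho$.

For (ii) we may assume $\sigma\not\equiv0$. Since $\log f$ is Lipschitz, there is $d_*>0$ such that its increments over distances $d\le d_*$ are at most $\sigma(d)/4$. Considering separately distances below and above $d_*$, we get
\[
[\log\tilde f]_\sigma\le\max\Big\{\frac34,\ [\log f]_\sigma+\frac{2\|\psi\|_\infty}{\sigma(d_*)}\Big\}<1
\]
for small $\rho$.
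\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
If $\om$ is not Dini, we replace $\sigma$ by $0$; the integral $I_a$ still diverges, and $f$ will be constant. If $\om$ is Dini, then $I_a=\infty$ forces $\sigma$ not to be Dini. In both cases Proposition \ref{prop:tear} applies. We may assume $\eta<1/2$.

Let $n=2$, and let $\{O_k\}_{k\ge1}$ be a base of nonempty open subsets of $Q$. Start from $(p^0,q^0,f^0)=(H,-H,1)$, for which $b^0=0$. Suppose that the $(k-1)$-th triple has been constructed. Since $\Phi^{k-1}_\sharp(p^{k-1}_{ss}\,dz)=dx$, there is a disc $D^k\Subset Q$ with $p^{k-1}_{ss}>0$ on its closure and $\Phi^{k-1}(D^k)\subset O_k$. Apply Proposition \ref{prop:tear} in $D^k$, with $2^{-k}\eta$ in place of $\eta$. We obtain the $k$-th triple and an open square $R_k\subset D^k$ on which $p^k_{ss}=0$. By (F3), $\Phi^k(R_k)\subset O_k$. The later discs do not meet $R_k$, because $p_{ss}$ vanishes there. Hence $p^j=p^k$ on $R_k$ for all $j\ge k$.

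The triples converge uniformly to some $(p,q,f)$, with $[\log f]_\sigma\le1$. The functions $b^k$ converge in $C^{2,\om}$ to $b=p+q$, with $\|b\|_{C^{2,\om}}\le\eta$. Define $c,u,v$ by \eqref{eq:cb} and \eqref{eq:uv}. They are the uniform limits of $c^k,u^k,v^k$, so $u+v+c\ge0$. A weak limit $\pi$ of the plans of Lemma \ref{lem:model} has marginals $f\,dx$ and $dy$, and $\int(u+v+c)\,d\pi=0$. Hence $\pi$ is optimal. After dividing both densities by $4$, it is therefore the plan induced by the optimal map $T=(T_1,T_2)$. Since $u$ is Lipschitz, \eqref{eq:foc} gives
\[
T_1=\partial_{x_1}u\qquad\text{a.e.}
\]

Suppose that $T$ agrees a.e.\ with a continuous map on some $O_k$. Then $u$ is differentiable in $x_1$ at every point of $O_k$. However, take $(s,t)\in R_k$. The convex function $p(\cdot,t)$ is affine near $s$, with some slope $\ell$, and $(\ell,t)=\Phi^k(s,t)\in O_k$. By \eqref{eq:uv}, the subdifferential of $u(\cdot,t)$ at $\ell$ contains a neighborhood of $s$. This is a contradiction.

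For $n>2$, write $x=(x_1,x_2,x'')$ and $y=(y_1,y_2,y'')$. Use the cost \eqref{eq:cb} with the same $b$, and a density proportional to $f(x_1,x_2)$. The potentials $u+|x''|^2/2$ and $v+|y''|^2/2$ show that the optimal map is $(T(x_1,x_2),x'')$, and the same argument applies.
\end{proof}

\end{document}
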